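\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\ef}[2]{\langle #1,#2\rangle}
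\newcommand{\dfn}[1]{{\bf #1}}

\title[The sharp constant in Haagerup's criterion]{Stably finite $C^*$-algebras and the sharp constant in Haagerup's trace criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a criterion of Haagerup, a unital $C^*$-algebra has no tracial state if and only if it contains elements $a_1,\dots,a_d$ with $\sum a_j^*a_j=1$ and $\sum a_ja_j^*\le c$ for some $d$ and some $c<1$. We solve the resulting quantitative form of Kaplansky's quasitrace problem: these relations can hold in a stably finite $C^*$-algebra exactly when $c\ge 1/(d-1)$. More generally, we find all values that a quasitrace can assign to a direct sum of projections whose partial traces add up to a scalar. The bounds come from linear matrix pencils, and their sharpness from Euler classes over moduli spaces of quiver representations.
\end{abstract}

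\maketitle

\tableofcontents

\section{Introduction}

The dimension function of a finite von Neumann factor extends to a linear trace. Kaplansky \cite{Kap51} introduced $AW^*$-algebras as an algebraic setting for this dimension theory, and asked whether every $AW^*$-factor of type $\mathrm{II}_1$ is a von Neumann algebra. Such a factor carries a quasitrace, that is, a tracial functional which is only required to be linear on commutative subalgebras. By the work of Blackadar and Handelman \cite{Han81,BH82}, every stably finite unital $C^*$-algebra has a quasitrace, and Kaplansky's question amounts to asking whether every such algebra has a tracial state. Haagerup \cite{Haa14} proved that quasitraces on exact $C^*$-algebras are traces; see also \cite{HT99} and the survey \cite{MR23}.

Haagerup's argument starts from a finite criterion \cite[Lemma 2.1]{Haa14}: a unital $C^*$-algebra has no tracial state if and only if it contains $a_1,\dots,a_d$ with
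\begin{equation}\label{e:haag}
\sum_{j=1}^d a_j^*a_j=1,\qquad \sum_{j=1}^d a_ja_j^*\le c
\end{equation}
for some $d$ and some $c<1$. Kaplansky's question thus splits into one question for each pair $(d,c)$: \emph{can \eqref{e:haag} hold in a stably finite $C^*$-algebra?} For $c\ge1$ there is a scalar solution. For $c<1/d$ there is no solution at all, because $1\le\sum_j\|a_j\|^2\le dc$. At $c=1/d$ a solution is given by $a_j=d^{-1/2}s_j$, where the $s_j$ generate the Cuntz algebra $\cO_d$, which is infinite. In this paper we answer the question for all $d$ and $c$.

To the best of our understanding, a negative answer to Kaplansky's original question has been found very recently by others. We have not seen that work, so we can neither cite it nor compare constructions, and we claim no priority for the mere existence of a nonlinear quasitrace. Our contribution is to locate exactly where linearity starts to fail and to determine how large the failure can be. The proofs do not presuppose any counterexample.

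\subsection{Main results}

All $C^*$-algebras below are unital and nonzero. Such an algebra $A$ is \dfn{stably finite} if every isometry in every $\M_n(A)$ is a unitary.

\begin{theorem}\label{t:haag}
Let $d\ge2$ and $c>0$. The relations \eqref{e:haag} have a solution in a stably finite $C^*$-algebra if and only if
\[c\ge\frac1{d-1}.\]
For $d\ge3$ there is an $AW^*$-factor of type $\mathrm{II}_1$ containing $a_1,\dots,a_d$ with
\[\sum_{j=1}^d a_j^*a_j=1,\qquad \sum_{j=1}^d a_ja_j^*=\frac1{d-1}.\]
\end{theorem}

Thus an algebra whose lack of traces is witnessed by two elements is never stably finite, whether or not it is exact. Three elements can witness it in a stably finite algebra, and the least possible constant is then $1/2$.

If $\sum_j a_j^*a_j=1$, then $(a_ja_l^*)_{j,l}$ is a projection in $\M_d(A)$ of dimension one whose diagonal entries add up to $\sum_j a_ja_j^*$. So Theorem \ref{t:haag} compares two ways of measuring a projection. Our second theorem makes this comparison in general. The \dfn{partial trace} of $P\in\M_d(A)$ is $\Tr P=\sum_jP_{jj}\in A$. Quasitraces are normalized by $\tau(1)=1$, and are extended to matrices so that $\tau(1_d)=d$.

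\begin{definition}
Fix integers $k,d\ge1$. A pair $(\lambda,\rho)\in\R^2$ is \dfn{attainable} if there are a $C^*$-algebra $A$, a quasitrace $\tau$ on $A$, and projections $P_1,\dots,P_k\in\M_d(A)$ such that
\[\sum_{i=1}^k\Tr P_i=\lambda1,\qquad \sum_{i=1}^k\tau(P_i)=\rho.\]
\end{definition}

If $\tau$ is linear, then $\rho=\lambda$. In general the outcome depends on the position of $\lambda$ relative to the open interval
\[I=\{t\in\R\colon t^2-kd\,t+k<0\},\]
which is nonempty precisely when $kd^2>4$.

\begin{theorem}\label{t:range}
Let $k,d\ge1$ and $\lambda\in\R$.
\begin{enumerate}
\item If $\lambda\in I$, then $(\lambda,\rho)$ is attainable if and only if
\[\frac{k}{kd-\lambda}\le\rho\le kd-\frac k\lambda.\]
Both endpoints are attained in $AW^*$-factors of type $\mathrm{II}_1$.
\item If $\lambda\notin I$ and $(\lambda,\rho)$ is attainable, then $\rho=\lambda$.
\end{enumerate}
\end{theorem}

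The interval in (1) contains $\lambda$ in its interior. For $d=1$ we are dealing with projections whose sum is a scalar. These were studied by Kruglyak, Rabanovich and Samo\u{\i}lenko \cite{KRS02}, who found that the possible scalars form the union of a closed interval with interior $I$ and a countable set.

\begin{corollary}\label{c:proj}
Every quasitrace is additive on any four projections whose sum is a scalar. For each $k\ge5$ there are projections $p_1,\dots,p_k$ in an $AW^*$-factor of type $\mathrm{II}_1$ with
\[p_1+\dots+p_k=\frac k2,\qquad \tau(p_1)+\dots+\tau(p_k)=2.\]
\end{corollary}

Let $C_k$ be the least constant such that $\tau(b_1+\dots+b_k)\le C_k\sum_i\tau(b_i)$ for all quasitraces and all positive $b_i$. Haagerup's inequality $\tau(a+b)^{1/2}\le\tau(a)^{1/2}+\tau(b)^{1/2}$ \cite[Section 3]{Haa14} gives $C_k\le k$. Corollary \ref{c:proj} gives $C_k\ge k/4$, so the linear order of growth is correct.

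Several ideas in the proofs have a history. Characteristic classes were used to obstruct the comparison of projections by Villadsen \cite{Vil98} and R\o rdam \cite{Ror03}. Obstructions of this kind lead to unexpected traces and quasitraces on products and ultrapowers in \cite{Rob15,APRT24}. Our base spaces are King's moduli spaces \cite{Kin94}, and our dimension counts follow the method of Schofield \cite{Sch92}. Part (2) of Theorem \ref{t:range} uses the reflections of \cite{KRS02}.

\subsection{Reader's guide}

Section \ref{s:prelim} collects the facts that we quote. Section \ref{s:stable} contains two dimension counts for stable representations. The inequalities in Theorems \ref{t:haag} and \ref{t:range} are derived in Section \ref{s:upper}. In Section \ref{s:sharp} we show that they are sharp, which completes the proofs of Theorem \ref{t:haag} and Theorem \ref{t:range}(1). Section \ref{s:add} treats Theorem \ref{t:range}(2) and Corollary \ref{c:proj}.

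\section{Preliminaries on quasitraces and quivers}\label{s:prelim}

From now on $k$ and $d$ are fixed. The indices $i$, $j$ and $v$ run over $\{1,\dots,k\}$, $\{1,\dots,d\}$ and $\{0,\dots,k\}$, respectively. For $t>0$ put
\[\varphi(t)=kd-\frac kt,\qquad h(t)=d-\frac tk-\frac1t=\frac{\varphi(t)-t}{k}.\]
Then $I=\{t>0\colon h(t)>0\}$, and $I$ is invariant under $t\mapsto kd-t$.

\subsection{Quasitraces}

A \dfn{quasitrace} on $A$ is a map $\tau\colon A\to\C$ with $\tau(1)=1$ which satisfies the following three conditions and extends to a map on $\M_2(A)$ that also satisfies them: $\tau(x^*x)=\tau(xx^*)\ge0$ for all $x$; $\tau(a+\sqrt{-1}\,b)=\tau(a)+\sqrt{-1}\,\tau(b)$ for self-adjoint $a,b$; and $\tau$ is linear on commutative $C^*$-subalgebras. Such maps are also called normalized $2$-quasitraces. We use three standard facts.

\begin{enumerate}
\item[(Q1)] A quasitrace extends uniquely to each $\M_n(A)$, with $A$ identified with the upper left corner. The quasitraces on $A$ form a convex set which is compact for pointwise convergence on matrices over $A$ \cite[Section II.4]{BH82}, \cite[Remark 2.27]{BK04}.
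\item[(Q2)] Let $A$ be stably finite. Every homomorphism $K_0(A)\to\R$ that is nonnegative on $K_0(A)^+$ and sends $[1]$ to $1$ has the form $[P]\mapsto\tau(P)$ for a quasitrace $\tau$ \cite[Theorem 3.3]{BR92}.
\item[(Q3)] Every extreme quasitrace on $A$ is the composition of a unital $*$-homomorphism into a finite $AW^*$-factor $\cN$ with the quasitrace of $\cN$ \cite[Sections 3 and 4]{Haa14}. Such a factor is stably finite, and two projections in $\M_n(\cN)$ with the same quasitrace are equivalent \cite{Ber72}.
\end{enumerate}
We write $\sim$ and $\precsim$ for Murray--von Neumann equivalence and subequivalence. Replacing each $P_i$ by $1_d-P_i$ shows that
\begin{equation}\label{e:compl}
(\lambda,\rho)\text{ is attainable}\iff(kd-\lambda,kd-\rho)\text{ is attainable},
\end{equation}
with the same $A$ and $\tau$.

\subsection{Representations}

Our quiver has a sink $0$, sources $1,\dots,k$, and $d$ arrows from each source to the sink. A \dfn{representation} $X$ of dimension $\alpha=(\alpha_0;\alpha_1,\dots,\alpha_k)$ is thus a family of linear maps $X_{ij}\colon\C^{\alpha_i}\to\C^{\alpha_0}$. These families form a vector space $\Rep(\alpha)$. A \dfn{subrepresentation} is a family of subspaces $Y_v\subseteq\C^{\alpha_v}$ with $X_{ij}Y_i\subseteq Y_0$. A \dfn{homomorphism} $f\colon M\to X$ is a family of linear maps $f_v$ with $X_{ij}f_i=f_0M_{ij}$.

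Write $|\alpha|=\sum_i\alpha_i$; the sink is not included in this sum. The \dfn{slope} of $\alpha\ne0$, or of a representation of that dimension, is $\mu(\alpha)=|\alpha|/\alpha_0\in[0,\infty]$. We call $\alpha$ \dfn{symmetric} if $\alpha_1=\dots=\alpha_k$. The \dfn{Euler form} is
\[\ef\alpha\beta=\sum_v\alpha_v\beta_v-d|\alpha|\beta_0.\]
A nonzero representation is \dfn{stable} if all its nonzero proper subrepresentations have strictly smaller slope. The stable representations form a Zariski open set $\Rep^s(\alpha)$. Finally, $X\in\Rep(\alpha)$ is \dfn{balanced} if
\begin{equation}\label{e:bal}
\sum_jX_{ij}^*X_{ij}=1\quad\text{for every }i,\qquad\sum_{i,j}X_{ij}X_{ij}^*=\mu(\alpha)1.
\end{equation}

\subsection{Moduli spaces}

The groups $\GL(\alpha)=\prod_v\GL_{\alpha_v}(\C)$ and $\U(\alpha)=\prod_v\U_{\alpha_v}(\C)$ act on $\Rep(\alpha)$ by change of basis.

\begin{theorem}[King {\cite[Sections 3--6]{Kin94}}]\label{t:king}
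Let all entries of $\alpha$ be positive.
\begin{enumerate}
\item In each $\GL(\alpha)$-orbit in $\Rep^s(\alpha)$, the balanced representations form exactly one $\U(\alpha)$-orbit.
\item Assume that $\gcd(\alpha_0,|\alpha|)=1$ and $\Rep^s(\alpha)\ne\emptyset$. Then every balanced representation is stable. The group $\GL(\alpha)/\C^*$ acts freely on $\Rep^s(\alpha)$, and the quotient $\cM_\alpha$ is a smooth irreducible projective variety. It carries algebraic vector bundles $E_v$ of rank $\alpha_v$ and bundle maps $x_{ij}\colon E_i\to E_0$ whose fibre over the class of $X$ is isomorphic to $X$.
\end{enumerate}
\end{theorem}

This is King's theory for the weight $\theta(\gamma)=|\alpha|\gamma_0-\alpha_0|\gamma|$, and \eqref{e:bal} is his moment map equation after rescaling. The coprimality in (2) ensures that $\alpha$ is indivisible and that no nonzero proper subrepresentation has slope $\mu(\alpha)$. The bundle $E_v$ is associated with the $\GL(\alpha)$-module $\C^{\alpha_v}\otimes\chi^{-1}$, where $\chi$ is a character of weight one on the scalars.

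\begin{lemma}\label{l:alg}
Under the assumptions of Theorem \ref{t:king}(2) there are a stably finite $C^*$-algebra $A_\alpha$ and projections $P_1,\dots,P_k\in\M_d(A_\alpha)$ with $\sum_i\Tr P_i=\mu(\alpha)1$ that have the following property. If $a,b$ are integers and $a[1]-b\sum_i[P_i]\in K_0(A_\alpha)^+$, then $a[E_0]-b\sum_i[E_i]$ is the class of a vector bundle in the topological $K$-group $K^0(\cM_\alpha)$.
\end{lemma}

\begin{proof}
The balanced representations form a compact set, which maps continuously onto $\cM_\alpha$ with the $\U(\alpha)$-orbits as fibres. So $\cM_\alpha$ is its topological quotient. The standard inner product on $\C^{\alpha_v}\otimes\chi^{-1}$ is $\U(\alpha)$-invariant, and hence descends to a continuous hermitian metric on $E_v$. For these metrics the maps $x_{ij}$ satisfy \eqref{e:bal}.

Let $A_\alpha$ be the algebra of continuous sections of $\End(E_0)$. It is stably finite since its fibres are matrix algebras. The column $(x_{ij})_j$ is an isometry $E_i\to E_0^{\oplus d}$. Its range projection $P_i=(x_{ij}x_{il}^*)_{j,l}$ lies in $\M_d(A_\alpha)$, and $\sum_i\Tr P_i=\mu(\alpha)1$. Sending a projection to its range bundle defines a homomorphism $K_0(A_\alpha)\to K^0(\cM_\alpha)$. It maps $[1]$ to $[E_0]$, $[P_i]$ to $[E_i]$, and positive classes to classes of bundles.
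\end{proof}

\section{Stable representations and their homomorphisms}\label{s:stable}

We show that a given representation embeds in a large stable representation of greater slope, and that the homomorphisms from a general representation to stable ones form a family of at most the expected dimension. Put $\|\beta\|^2=\sum_v\beta_v^2$.

\begin{lemma}\label{l:embed}
Let $M\in\Rep(\beta)$, where $\beta=0$ is allowed. Let $\delta$ be symmetric, with $\delta_v\ge\beta_v$ for all $v$ and $t=\mu(\delta)\in I$. Assume that every nonzero subrepresentation of $M$ has slope less than $t$, and that
\begin{equation}\label{e:large}
h(t)(\delta_0-\beta_0)>(1+1/t)\|\beta\|^2.
\end{equation}
Then $M$ is a subrepresentation of a stable representation of dimension $\delta$. In particular, $\Rep^s(\delta)\ne\emptyset$ for every symmetric $\delta$ with $\mu(\delta)\in I$.
\end{lemma}

\begin{proof}
View $M_v=\C^{\beta_v}$ as a subspace of $\C^{\delta_v}$. Let $R$ be the affine space of all $X\in\Rep(\delta)$ such that each $X_{ij}$ restricts to $M_{ij}$. We show that the members of $R$ that are not stable lie in a proper subvariety.

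Suppose $X\in R$ has a nonzero proper subrepresentation $Y$ of slope at least $t$. Let $\gamma,\eta,\zeta$ be the dimensions of $Y\cap M$, $Y/(Y\cap M)$ and $X/Y$, so that $\gamma+\eta+\zeta=\delta$. The assumption on $M$ gives $|\gamma|\le t\gamma_0$ and $\eta\ne0$. Since also $\zeta\neq0$, we obtain
\begin{equation}\label{e:types}
|\eta|\ge t\eta_0,\qquad|\zeta|\le t\zeta_0,\qquad|\eta|\ge1,\qquad\zeta_0\ge1.
\end{equation}

Fix $\gamma,\eta,\zeta$ satisfying \eqref{e:types}. The families of subspaces $Y_v$ with $\dim Y_v=\gamma_v+\eta_v$ and $\dim(Y_v\cap M_v)=\gamma_v$ form a variety of dimension
\[\sum_v\gamma_v(\beta_v-\gamma_v)+\sum_v\eta_v\zeta_v\le\tfrac14\|\beta\|^2+\sum_v\eta_v\zeta_v.\]
For $X\in R$, the values of $X_{ij}$ on a complement of $Y_i\cap M_i$ in $Y_i$ can be chosen freely. Hence the $X\in R$ having a given $Y$ as a subrepresentation form either the empty set or an affine subspace of codimension $d|\eta|\zeta_0$. So the set of $X\in R$ with a subrepresentation of type $(\gamma,\eta,\zeta)$ has codimension at least $-\ef\eta\zeta-\frac14\|\beta\|^2$.

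Write $\eta_i=|\eta|/k+u_i$ and $\gamma_i=|\gamma|/k+w_i$. Since $\delta$ is symmetric, $\zeta_i=|\zeta|/k-u_i-w_i$. Therefore
\[\sum_i\eta_i\zeta_i=\frac{|\eta||\zeta|}k-\sum_iu_i(u_i+w_i)\le\frac{|\eta||\zeta|}k+\frac14\sum_iw_i^2\le\frac{|\eta||\zeta|}k+\frac14\|\beta\|^2.\]
Together with \eqref{e:types} this yields $\ef\eta\zeta\le-h(t)|\eta|\zeta_0+\frac14\|\beta\|^2$. The codimension above is thus at least $h(t)|\eta|\zeta_0-\frac12\|\beta\|^2$. By \eqref{e:types} again,
\[\delta_0-\beta_0\le\eta_0+\zeta_0\le|\eta|/t+\zeta_0\le(1+1/t)|\eta|\zeta_0,\]
so the codimension is positive by \eqref{e:large}. There are only finitely many types, which proves the first assertion. The second is the case $\beta=0$.
\end{proof}

The pairs consisting of $M\in\Rep(\beta)$ and a subrepresentation of dimension $\kappa$ form a vector bundle over a product of Grassmannians, of total dimension $\dim\Rep(\beta)+\ef\kappa{\beta-\kappa}$; compare \cite{Sch92}. By the theorem on fibre dimensions, all $M$ in a dense open subset of $\Rep(\beta)$ have the following property: for every $\kappa$, the variety of subrepresentations of $M$ of dimension $\kappa$ is empty or has dimension at most $\ef\kappa{\beta-\kappa}$. We call such $M$ \dfn{general}.

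\begin{lemma}\label{l:dim}
Let $\beta,\delta$ be symmetric with positive entries, and let $M\in\Rep(\beta)$ be general. Then the variety
\[\widetilde Z=\{(X,f)\colon X\in\Rep^s(\delta),\ 0\ne f\in\Hom(M,X)\}\]
is empty or has dimension at most $\dim\Rep(\delta)+\ef\beta\delta$.
\end{lemma}

\begin{proof}
Consider a nonempty stratum of $\widetilde Z$ on which the kernel and the image of $f$ have dimensions $\kappa$ and $\gamma=\beta-\kappa$. The kernel varies in a family of dimension at most $\ef\kappa\gamma$; in particular $\ef\kappa\gamma\ge0$. Given the kernel, the linear maps $f_v$ depend on $\sum_v\gamma_v\delta_v$ parameters. Given $f$, each $X_{ij}$ is prescribed on the image of $f_i$, which amounts to $d|\gamma|\delta_0$ independent conditions. So the stratum has dimension at most
\[\dim\Rep(\delta)+\ef\kappa\gamma+\ef\gamma\delta.\]
As $\ef\beta\delta=\ef\kappa\delta+\ef\gamma\delta$, it remains to prove $\ef\kappa\gamma\le\ef\kappa\delta$.

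The image of $f$ is a nonzero subrepresentation of a stable representation, so $\mu(\gamma)\le\mu(\delta)$ and $0<\gamma_0\le\delta_0$. Consider the nondecreasing function
\[g(s)=\kappa_0-d|\kappa|+\frac{|\kappa|}k\,s.\]
Since $\delta$ is symmetric, $\ef\kappa\delta=\delta_0\,g(\mu(\delta))$. Since $\kappa_i+\gamma_i$ does not depend on $i$, we have $\sum_i\kappa_i\gamma_i\le|\kappa||\gamma|/k$, and so $0\le\ef\kappa\gamma\le\gamma_0\,g(\mu(\gamma))$. Thus $g(\mu(\gamma))\ge0$, and
\[\ef\kappa\gamma\le\gamma_0\,g(\mu(\gamma))\le\delta_0\,g(\mu(\delta))=\ef\kappa\delta.\qedhere\]
\end{proof}

\section{Balanced representations and their inequalities}\label{s:upper}

A balanced representation supplies the coefficients of a matrix pencil in the $P_i$ that is bounded below. This turns a bound on partial traces into a comparison of projections, which every quasitrace must respect.

\begin{proposition}\label{p:pencil}
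Assume that there is a balanced representation of dimension $(n;b,\dots,b)$ with $n,b\ge1$, and let $\sigma=kb/n$. Let $P_1,\dots,P_k\in\M_d(A)$ be projections with $\sum_i\Tr P_i\le\lambda1$, where $\lambda<\sigma$. Then
\begin{equation}\label{e:sub}
1_n\precsim\bigoplus_i(1_d-P_i)^{\oplus b}.
\end{equation}
Consequently $\sum_i\tau(P_i)\le\varphi(\sigma)$ for every quasitrace $\tau$ on $A$.
\end{proposition}

\begin{proof}
Let $M$ be the balanced representation and $e_1,\dots,e_b$ the standard basis of $\C^b$. Let $\Xi_{il}$ be the scalar $d\times n$ matrix whose $j$th row is $(M_{ij}e_l)^*$. By \eqref{e:bal},
\[\sum_{i,l}\Xi_{il}^*\Xi_{il}=\sigma1_n,\]
and for each $i$ the matrices $\Xi_{i1},\dots,\Xi_{ib}$ are orthonormal for the Hilbert--Schmidt inner product.

The sum of $\Xi^*P_i\Xi$ over an orthonormal basis of the scalar $d\times n$ matrices does not depend on the basis. Using matrix units, we see that it equals $(\Tr P_i)1_n$. All its terms are positive, so $\sum_l\Xi_{il}^*P_i\Xi_{il}\le(\Tr P_i)1_n$. Let $T$ be the block column with blocks $(1_d-P_i)\Xi_{il}$. Then
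\[T^*T=\sigma1_n-\sum_{i,l}\Xi_{il}^*P_i\Xi_{il}\ge(\sigma-\lambda)1_n,\]
and the isometry $T(T^*T)^{-1/2}$ implements \eqref{e:sub}. Applying $\tau$ gives $n\le b\big(kd-\sum_i\tau(P_i)\big)$, which is the last assertion.
\end{proof}

\begin{corollary}\label{c:upper}
Let $I\ne\emptyset$ and $\inf I\le\lambda<\sup I$. If $(\lambda,\rho)$ is attainable, then $\rho\le\varphi(\lambda)$.
\end{corollary}

\begin{proof}
Every rational $\sigma\in I$ is the slope of a symmetric dimension vector. By Lemma \ref{l:embed} and Theorem \ref{t:king}(1), there is a balanced representation of that dimension. Apply Proposition \ref{p:pencil} and let $\sigma$ decrease to $\lambda$.
\end{proof}

\begin{example}\label{ex:two}
Let $k=1$ and $d=2$, so that $I=\emptyset$. For $n\ge2$ define $M_{11},M_{12}\colon\C^{n-1}\to\C^n$ by
\[M_{11}e_l=\sqrt{\frac{n-l}n}\,e_l,\qquad M_{12}e_l=\sqrt{\frac ln}\,e_{l+1}.\]
This is a balanced representation of slope $(n-1)/n$. Proposition \ref{p:pencil} therefore applies to every $\lambda<1$.
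\end{example}

\section{Sharpness of the inequalities}\label{s:sharp}

\subsection{An Euler class}

By \eqref{e:sub}, the class $(kdb-n)[1]-b\sum_i[P_i]$ is positive in $K_0$ when $kb/n\in I$ exceeds $\lambda$. We now show that over large moduli spaces it is not positive when $kb/n$ is below $\lambda$.

\begin{proposition}\label{p:euler}
Let $\beta=(n;b,\dots,b)$ and $\delta$ be symmetric, with slopes in $I$ and $\mu(\beta)<\mu(\delta)=t$. Assume that $\delta_v\ge\beta_v$ for all $v$, that \eqref{e:large} holds, and that $\gcd(\delta_0,|\delta|)=1$. Then the projections of Lemma \ref{l:alg} satisfy
\[(kdb-n)[1]-b\sum_i[P_i]\notin K_0(A_\delta)^+.\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:embed} we can choose $M\in\Rep(\beta)$ that is both stable and general. On $\cM=\cM_\delta$ consider the bundles
\[F=\bigoplus_v\Hom(\C^{\beta_v},E_v),\qquad G=\bigoplus_{i,j}\Hom(\C^{\beta_i},E_0)\]
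and the map $F\to G$ given by $f\mapsto(x_{ij}f_i-f_0M_{ij})_{i,j}$. Its kernel over the class of $X$ is $\Hom(M,X)$. Moreover,
\[\rk F-\rk G=\ef\beta\delta,\qquad[G]-[F]=(kdb-n)[E_0]-b\sum_i[E_i].\]
By Lemma \ref{l:alg} it suffices to show that $[G]-[F]$ is not the class of a topological vector bundle.

Let $\pi\colon\PP\to\cM$ be the bundle of lines in $F$. It is a smooth irreducible projective variety. Let $\cO(-1)\subseteq\pi^*F$ be the tautological line bundle, and for a bundle $W$ on $\cM$ write $W(1)=\Hom(\cO(-1),\pi^*W)$. The map $F\to G$ defines an algebraic section of $G(1)$. Its zero set $Z$ consists of the lines spanned by nonzero homomorphisms $M\to X$.

All nonzero subrepresentations of $M$ have slope at most $\mu(\beta)<t$, so $Z\ne\emptyset$ by Lemma \ref{l:embed}. The variety $\widetilde Z$ of Lemma \ref{l:dim} maps onto $Z$, and the fibres are free orbits of $(\GL(\delta)/\C^*)\times\C^*$. Since $\dim\cM=\dim\Rep(\delta)-\dim\GL(\delta)+1$, that lemma gives
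\[\dim Z\le\dim\cM-1+\ef\beta\delta=\dim\PP-\rk G.\]
On the other hand $Z$ is locally defined by $\rk G$ equations, so each of its components has codimension exactly $\rk G$. The top Chern class of $G(1)$ is therefore represented by a sum of these components with positive multiplicities \cite[Proposition 14.1]{Ful98}. Such a cycle has positive degree with respect to an ample class. Hence
\begin{equation}\label{e:nonzero}
c_{\rk G}(G(1))\ne0\quad\text{in }H^*(\PP;\Q).
\end{equation}

Suppose now that $[G]=[F]+[W]$ for a topological vector bundle $W$. Then $\rk G=\rk F+\rk W$ and $[G(1)]=[F(1)]+[W(1)]$, so the Whitney formula gives
\[c_{\rk G}(G(1))=c_{\rk F}(F(1))\,c_{\rk W}(W(1)).\]
The inclusion $\cO(-1)\subseteq\pi^*F$ is a nowhere vanishing section of $F(1)$. So the first factor is zero, contrary to \eqref{e:nonzero}.
\end{proof}

The relation $\sum_i\Tr P_i=\mu(\delta)1$ involves the same number of terms for all $\delta$. It therefore survives in a limit, together with all the obstructions just found.

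\begin{proposition}\label{p:limit}
For every $\lambda\in I$, the pair $(\lambda,\varphi(\lambda))$ is attained in an $AW^*$-factor of type $\mathrm{II}_1$.
\end{proposition}

\begin{proof}
Choose vectors $\beta^{(r)}=(n_r;b_r,\dots,b_r)$, $r\ge1$, with $b_r\to\infty$, whose slopes lie in $I$, are less than $\lambda$, and converge to $\lambda$. Put $m_r=kdb_r-n_r$. Then $m_r/b_r\to\varphi(\lambda)$.

For a prime $N>k$, let $L$ be one of $\lceil\lambda N/k\rceil$ and $\lceil\lambda N/k\rceil+1$ that is not divisible by $N$. The vector $\delta=(N;L,\dots,L)$ satisfies $\gcd(\delta_0,|\delta|)=1$ and $\lambda\le\mu(\delta)\le\lambda+2k/N$. For fixed $r$ and large $N$, the pair $\beta^{(r)},\delta$ meets the assumptions of Proposition \ref{p:euler}. Choose such an $N\ge r$ for each $r$. We obtain stably finite algebras $A_r$ and projections $P_{i,r}\in\M_d(A_r)$ with $\sum_i\Tr P_{i,r}=t_r1$, where $t_r\to\lambda$, and
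\begin{equation}\label{e:notpos}
m_r[1]-b_r\xi_r\notin K_0(A_r)^+,\qquad\text{where }\xi_r=\sum_i[P_{i,r}].
\end{equation}

Let $A=\prod_rA_r/\bigoplus_rA_r$, let $P_i\in\M_d(A)$ be the class of $(P_{i,r})_r$, and let $\xi=\sum_i[P_i]$. Then $\sum_i\Tr P_i=\lambda1$. By functional calculus, projections over $A$ lift to sequences of projections, and a partial isometry between two of them lifts to partial isometries between the lifts for all large $r$. In particular $A$ is stably finite. We claim that for integers $a$ and $b\ge1$,
\begin{equation}\label{e:claim}
a[1]-b\xi\in K_0(A)^+\quad\Longrightarrow\quad a/b\ge\varphi(\lambda).
\end{equation}
Suppose that the class is positive and $a/b<\varphi(\lambda)$. As $\varphi(\lambda)>0$, we may assume $a\ge0$. There are projections $e,f$ over $A$ with $\bigoplus_iP_i^{\oplus b}\oplus e\oplus f\sim1_a\oplus f$. Lifting this equivalence shows that $a[1]-b\xi_r\in K_0(A_r)^+$ for large $r$. Let $s_r=\lceil b_r/b\rceil$. Then $s_ra/b_r\to a/b<\lim m_r/b_r$, so $s_ra\le m_r$ for large $r$. For such $r$ the class
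\[m_r[1]-b_r\xi_r=s_r\big(a[1]-b\xi_r\big)+(m_r-s_ra)[1]+(s_rb-b_r)\xi_r\]
is positive. This contradicts \eqref{e:notpos} and proves \eqref{e:claim}.

Next we construct a state as in \cite{GH76}. Let $V=K_0(A)\otimes\Q$, and let $V^+$ be the rational cone generated by $K_0(A)^+$. It has the order unit $[1]$. By \eqref{e:claim}, $s[1]-\xi\in V^+$ implies $s\ge\varphi(\lambda)$. In particular $V^+\ne V$, so $-[1]\notin V^+$. Thus
\[\nu(y)=\inf\{s\in\Q\colon s[1]-y\in V^+\}\]
is a real-valued sublinear function on $V$, and $\nu(\xi)\ge\varphi(\lambda)$. The Hahn--Banach theorem gives a $\Q$-linear map $\omega\colon V\to\R$ with $\omega\le\nu$ and $\omega(\xi)=\nu(\xi)$. From $\omega\le\nu$ we get $\omega\ge0$ on $V^+$ and $\omega([1])=1$. By (Q2), some quasitrace on $A$ satisfies $\sum_i\tau(P_i)\ge\varphi(\lambda)$.

In view of Corollary \ref{c:upper}, the maximum of the continuous affine function $\tau\mapsto\sum_i\tau(P_i)$ is exactly $\varphi(\lambda)$. By (Q1) it is attained at an extreme quasitrace. By (Q3), the images of the $P_i$ in a finite $AW^*$-factor attain $(\lambda,\varphi(\lambda))$. Since $\varphi(\lambda)>\lambda$, this factor is not a matrix algebra, so it has type $\mathrm{II}_1$.
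\end{proof}

\subsection{Proofs of Theorem \ref{t:range}(1) and Theorem \ref{t:haag}}

\begin{proof}[Proof of Theorem \ref{t:range}(1)]
Let $\lambda\in I$. By Corollary \ref{c:upper} and Proposition \ref{p:limit}, the largest $\rho$ for which $(\lambda,\rho)$ is attainable is $\varphi(\lambda)$, and it occurs in a factor of type $\mathrm{II}_1$. Applying this to $kd-\lambda\in I$ and using \eqref{e:compl}, we find that the smallest $\rho$ is
\[kd-\varphi(kd-\lambda)=\frac k{kd-\lambda},\]
and that it also occurs in such a factor. The intermediate values are attained on the direct sum of the two factors, by convex combinations of their quasitraces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:haag}]
We take $k=1$. Note that $1/(d-1)\in I$ when $d\ge3$.

Suppose \eqref{e:haag} holds in $A$ with $c<1/(d-1)$. There is a balanced representation of some dimension $(n;b)$ with
\[c<\frac bn<\frac1{d-1}.\]
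For $d=2$ this follows from Example \ref{ex:two}, and for $d\ge3$ from Lemma \ref{l:embed} and Theorem \ref{t:king}(1). The projection $P=(a_ja_l^*)_{j,l}$ satisfies $P\sim1$ and $\Tr P\le c$. Adding $b$ copies of $P$ to both sides of \eqref{e:sub} gives $1_{n+b}\precsim1_{db}$. Since $n+b>db$, the algebra $A$ is not stably finite.

For the converse it is enough to treat $c=1/(d-1)$. If $d=2$, take $A=\C$, $a_1=1$ and $a_2=0$. If $d\ge3$, apply Proposition \ref{p:limit} with $\lambda=1/(d-1)$, for which $\varphi(\lambda)=1$. We get an $AW^*$-factor $\cN$ of type $\mathrm{II}_1$ and a projection $P\in\M_d(\cN)$ with $\Tr P=\lambda1$ and $\tau(P)=1$. By (Q3), $\cN$ is stably finite and $P\sim1$. So there is a column $a=(a_j)_j$ over $\cN$ with $a^*a=1$ and $aa^*=P$. Its entries satisfy $\sum_ja_j^*a_j=1$ and $\sum_ja_ja_j^*=\Tr P=1/(d-1)$.
\end{proof}

\section{The additive case}\label{s:add}

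It remains to consider $\lambda\notin I$. Besides \eqref{e:compl} we need a second symmetry, which for $d=1$ is one of the reflections in \cite{KRS02}. For $t>1/d$ put $\iota(t)=t/(dt-1)$.

\begin{lemma}\label{l:refl}
If $(\lambda,\rho)$ is attainable and $\lambda\ne\rho$, then $\lambda,\rho>1/d$ and $(\iota(\lambda),\iota(\rho))$ is attainable.
\end{lemma}

\begin{proof}
Let $A,\tau,P_i$ attain $(\lambda,\rho)$. The $P_i$ are not all zero, so $\lambda>0$. Let $x_{ij}$ be the $j$th row of $P_i$. Then $\sum_jx_{ij}^*x_{ij}=P_i$, and the block row $x=(x_{ij})_{i,j}$ satisfies $xx^*=\lambda1$. Hence $\lambda^{-1}x^*x$ is a subprojection of $\bigoplus_{i,j}P_i$ that is equivalent to $1$. The complementary projection
\[q=\bigoplus_{i,j}P_i-\lambda^{-1}x^*x\]
has $\tau(q)=d\rho-1$; in particular $\rho>0$. Let $y_{ij}$ be the block column of $q$ with index $(i,j)$. Then
\[\sum_jy_{ij}^*y_{ij}=(d-\lambda^{-1})P_i,\qquad\sum_{i,j}y_{ij}y_{ij}^*=q.\]
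Thus $\lambda\ge1/d$. Equality would give $q=0$ and $\rho=1/d=\lambda$, so $\lambda>1/d$.

Let $B=q\M_{kd^2}(A)q$. The matrices $P_i'=\iota(\lambda)(y_{ij}y_{il}^*)_{j,l}\in\M_d(B)$ are projections with $P_i'\sim P_i$ and $\sum_i\Tr P_i'=\iota(\lambda)q$. From $0<\rho=\sum_i\tau(P_i')\le kd\,\tau(q)$ we get $\rho>1/d$. The algebra $B$, the quasitrace $\tau/\tau(q)$ and the projections $P_i'$ attain $(\iota(\lambda),\iota(\rho))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:range}(2)]
Let $(\lambda,\rho)$ be attainable with $\lambda\ne\rho$. We must show that $\lambda\in I$. Put $\Delta(t)=t^2-kd\,t+k$ and
\[\psi(t)=kd-\iota(t)=t-\frac{d\,\Delta(t)}{dt-1}\qquad(t>1/d).\]
The map $\psi$ is injective. By Lemma \ref{l:refl} and \eqref{e:compl}, $(\psi(\lambda),\psi(\rho))$ is again an attainable pair with distinct coordinates. So the $\psi$-orbits of $\lambda$ and $\rho$ stay in $(1/d,\infty)$.

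Let $t_0\in\{\lambda,\rho\}$. If $\Delta$ had no root in $(-\infty,t_0]$, then $t-\psi(t)$ would be bounded below by a positive constant on $(1/d,t_0]$, and the orbit of $t_0$ would leave $(1/d,\infty)$. So $\Delta$ has real roots $\lambda_-\le\lambda_+$, and $\lambda,\rho\ge\lambda_-$. By \eqref{e:compl}, also $\lambda,\rho\le kd-\lambda_-=\lambda_+$. Since $\lambda\ne\rho$, the interval $I=(\lambda_-,\lambda_+)$ is nonempty.

If $\lambda=\lambda_-$, then Corollary \ref{c:upper} gives $\rho\le\varphi(\lambda_-)=\lambda_-$, so $\rho=\lambda$, a contradiction. The case $\lambda=\lambda_+$ is excluded by \eqref{e:compl}. Hence $\lambda\in I$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:proj}]
Take $d=1$. For $k=4$ the interval $I$ is empty, and Theorem \ref{t:range}(2) applies. For $k\ge5$ we have $k/2\in I$, and the lower endpoint in Theorem \ref{t:range}(1) equals $2$.
\end{proof}

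\begin{example}
Let $k=5$ and $d=1$, so that $I=\big(\frac{5-\sqrt5}2,\frac{5+\sqrt5}2\big)$. For five projections with $p_1+\dots+p_5=2$, the possible values of $\sum_i\tau(p_i)$ fill the interval $[5/3,5/2]$. If the projections add up to $5/2$, the values fill $[2,3]$. If they add up to $4/3\notin I$, then $\sum_i\tau(p_i)=4/3$ for every quasitrace.
\end{example}

\end{document}
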